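# Relational Frames and the Complexity of Dynamic Reachability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dynamic reachability is the problem of testing for paths in an $N$-vertex directed graph while edges are being added. We prove that it requires $\Omega((\log N/\log\log N)^2)$ cell probes per operation, even with amortization and two-sided error, improving the bound $\widetilde\Omega(\log^{3/2}N)$ of Larsen and Yu. The result follows from a lower bound for dynamic set disjointness that is tight for small sets. The proof treats a query as a client that is parametric in the memory it does not touch, a view that resembles Birkedal and Yang's relational interpretation of separation logic.

## 1. Introduction

The cell-probe model [18] charges an implementation of a mutable abstract data type only for its memory accesses, so its lower bounds apply to every implementation on a word RAM. With words of logarithmic size, the highest bound known for the time per operation is $\Omega((\log n/\log\log n)^2)$. Larsen [10] first reached it for queries with long answers. For one-bit answers, Larsen, Weinstein and Yu [11] obtained $\widetilde\Omega(\log^{3/2}n)$, and Larsen and Yu [12] extended that bound to reachability. Ko [8] recently reached Larsen's bound for a Boolean problem, the inner-product form of Pătraşcu's multiphase problem [14].

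The form of the multiphase problem that underlies reachability and shortest paths is set disjointness. We are given lists $S_1,\dots,S_m$ of elements of $[n]=\{1,\dots,n\}$, and must maintain an initially empty set $X$ under two operations:
$$
\mathsf{insert}(v):\quad X:=X\cup\{v\},
\qquad\qquad
\mathsf{disjoint}(q):\quad \text{accept iff } S_q\cap X=\emptyset .
$$
If we draw an edge $q\to v$ for each $v\in S_q$ and an edge $v\to z$ for each $v\in X$, then the query accepts exactly when $q$ cannot reach $z$.

Ko's theorem does not cover this problem, as he points out. His method turns a fast data structure into a protocol with a small advantage over random guessing. For disjointness, revealing a few elements of $X$ already gives such an advantage.

```
insert₀(v)   ≡  mark[v] := 1
disjoint₀(q) ≡  accept iff mark[v] = 0 for every v in S_q

insert₁(v)   ≡  for every q with v in S_q:  hit[q] := 1
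disjoint₁(q) ≡  accept iff hit[q] = 0
```
*Figure 1: Set Modules*

To see the underlying difficulty, consider the two implementations in Figure 1, for random lists of length $L$ and $m$ much larger than $n$. The first has fast insertions and scans $L$ cells per query. The second has fast queries and very slow insertions. One expects that fast insertions force a scan.

The usual attempt at a proof gives a decoder an old copy of the memory, together with a small sample of the cells written since. The decoder then runs queries to learn about the recent insertions. But suppose that it runs $\mathsf{disjoint}_0(q)$ and sees only zeros. It cannot tell whether those zeros are current or were overwritten outside the sample, so it does not know which answers to trust.

In this paper we overcome this difficulty for disjointness. With $w$-bit words and insertion time $u$, we show that queries need
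$$
\Omega\left(\min\left\{\frac{L\log n}{w},\ \Bigl(\frac{\log n}{\log(uw)}\Bigr)^{2}\right\}\right)
$$
probes. For logarithmic words and polylogarithmic insertion time, scanning is therefore optimal for all $L\le(\log n/\log\log n)^2$. We deduce the bound $\Omega((\log N/\log\log N)^2)$ for reachability, undirected distances and cycle detection.

The proof uses two ideas that have analogues in Birkedal and Yang's parametric model of separation logic [4]. The first is to read a fact about one execution as a relation between executions, quantified over all *frames*, that is, over everything the rest of the heap might hold. In their work, this shows that a verified client cannot distinguish two representations of a module. Here the client is a query, and the module's private state consists of the recently written cells outside the sample. We never decide whether the decoder's run is the real one. That run describes, all at once, every history whose private cells avoid the set $A$ of cells it read.

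The second idea is closure under observations. We pass from $A$ to the set $A^\bot$ of those histories, and then to the set $A^{\bot\bot}$ of elements that they do not insert. If the run accepts, correctness forces $S_q\subseteq A^{\bot\bot}$. We show that the closure is small, and that a fixed sample of histories suffices to compute it for all $A$. Thus $A$ is a compressed description of $S_q$. Random lists have no short descriptions, so $A$ must be large.

### 1.1. Related Work

We divide updates into epochs as Fredman and Saks did [6], and sample the cells of one epoch as Larsen did [10], building on [13, 17]. The problem of identifying the queries that a sample answers correctly is discussed in [8, 10, 11].

The closest work is Ko's [8]. He adds a communication round in which a simulated query is verified against the real memory. Following Ko and Weinstein [9], he also exploits the fact that the updated cells cannot carry much information about a typical preprocessed set. Both ideas have counterparts here: membership in $A^\bot$ is a verification, and Section 6 relies on $m$ being much larger than $n$. The difference is that we keep only verified *accepting* runs, and replace discrepancy by a bound on the closure. This one-sided analysis is in the spirit of the corruption bounds for disjointness [3, 16]. Proposition 5.1 is an exponentially weighted version of the density-restoring argument of [7], and Proposition 5.2 is a standard sparse approximation, as in [2].

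The resemblance to [4] concerns only its first-order core. Higher types and FM domains play no role, and for decision trees the frame property itself is elementary. The new part is the quantitative analysis of the closure.

For graph problems, the best earlier bounds known to us on the larger of the update and query times are $\Omega(\log N)$ for connectivity [15], $\widetilde\Omega(\log^{3/2}N)$ for reachability [12], and Ko's bound for the *parity* of the number of paths [8]. Polynomial bounds are known under complexity conjectures [1, 14], and for data structures with restricted adaptivity [5, 9]. Our bounds need neither kind of assumption.

Sections 2 and 3 fix the model and state the main theorem. Section 4 gives the relational interpretation of queries, and Section 5 proves two properties of the closure. Section 6 constructs the hard lists, and Section 7 proves the lower bound. Section 8 applies it to graphs, and Section 9 describes what remains open.

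## 2. Programs and Memories

Let $\mathit{Loc}=\{0,\dots,2^w-1\}$. A *heap* is a partial function from $\mathit{Loc}$ to $w$-bit words, and a *memory* is a total one. We write $h\bullet h'$ for the union of heaps with disjoint domains, and $h|_A$ for the restriction of $h$ to $A$.

A data structure keeps all its state in a memory. An operation reads and writes cells adaptively, and its cost is the number of cells accessed. It may use private coins and a random string shared by all operations. We require that, in every fixed sequence of operations, each query is answered correctly with probability at least $2/3$. Unless we speak of amortization, the *time* of an operation is its expected cost, maximized over sequences.

A *program* is a finite decision tree. Its inner nodes are labelled by locations and have one child for each word, and its leaves accept or reject. The *footprint* $\mathsf{fp}(c,h)$ is the set of locations on the path that program $c$ takes on memory $h$. Once its argument and coins are fixed, a query determines a program, even if it writes to memory. We keep its first read of each cell that it has not already overwritten, and count divergence as rejection.

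We use three standard tail bounds. If $W$ is a sum of independent $0/1$ variables and $\mathbb E W\le M$, then
$$
\Pr[W\ge 2M]\le\exp(-M/3),
\qquad
\Pr[W\ge y]\le(3M/y)^y\quad\text{for } y\ge M. \tag{1}
$$
Hoeffding's inequality says that the average of $K$ independent variables, with values in an interval of length $b$, differs from its mean by more than $\delta$ with probability at most $2\exp(-2K\delta^2/b^2)$.

## 3. Dynamic Set Disjointness

Logarithms written $\log$ are binary. Throughout, $n$ exceeds a sufficiently large absolute constant, $m=n^6$, and $L,u,w$ are positive integers with
$$
L\le n^{1/4},\qquad w\ge\log n,\qquad uw\le n^{1/40}. \tag{2}
$$
A *family* $S$ consists of lists $S_q=(S_q(1),\dots,S_q(L))\in[n]^L$ for $q\in[m]$. Entries of a list are counted with multiplicity. A data structure for $S$ implements $\mathsf{insert}$ and $\mathsf{disjoint}$. Its operations and its initial memory may depend on $S$ in any way, so preprocessing is free.

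**Theorem 3.1.** *There is an absolute constant $\varepsilon>0$ with the following property. For all $n,L,u,w$ as above, there is a family $S$ such that every data structure for $S$ with insertion time at most $u$ has query time at least*
$$
\varepsilon\cdot\min\left\{\frac{L\log n}{w},\ \Bigl(\frac{\log n}{\log(uw)}\Bigr)^{2}\right\}.
$$

The first implementation in Figure 1 gives a matching upper bound for short lists.

**Corollary 3.2.** *Let $\log n\le w=O(\log n)$ and $L\le(\log n/\log\log n)^2$. For any fixed polylogarithmic bound on the insertion time, the optimal query time for the worst family is $\Theta(L)$.*

The proof of the theorem occupies Sections 4–7. It uses the parameters
$$
\beta=(uw)^4,\qquad
k=\Bigl\lfloor\frac{\log n}{10\log\beta}\Bigr\rfloor,\qquad
T=\min\Bigl\{k^2,\ \frac{L\log n}{1000\,w}\Bigr\},
$$
$$
\tau=\lfloor T/k\rfloor,\qquad
\alpha=\beta^{-\tau}/40 .
$$
There will be $k$ epochs, with lengths growing by a factor $\beta$. A fast query reads at most $T$ cells, of which at most $\tau$ belong to a chosen epoch. Up to a constant, $\alpha$ is the probability that $\tau$ given cells are all sampled.

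By (2), we have $k\ge1$ and $\log^4 n\le\beta\le\beta^k\le n^{1/10}$. Since $\tau\le k$ and $\tau\le T\le L/1000$,
$$
\alpha\ge n^{-1/8}
\qquad\text{and}\qquad
\alpha\ge\beta^{-L/1000}/40. \tag{3}
$$
We call $A\subseteq\mathit{Loc}$ *short* if $|A|\le T$. The number of short sets is at most
$$
(2^w+1)^{\lfloor T\rfloor}\le 2^{2wT}\le n^{L/500}. \tag{4}
$$

## 4. Relational Interpretation of Queries

As in [4], the separating conjunction of relations $r,r'$ on heaps is defined by
$$
h_0\,[r*r']\,h_1
\iff
h_0=g_0\bullet g_0' \text{ and } h_1=g_1\bullet g_1'
\text{ for some } g_0\,[r]\,g_1,\ g_0'\,[r']\,g_1' .
$$
Let $\mathsf{eq}(g)$ be the relation $\{(g,g)\}$. A single run of a program gives a relational specification that holds for every frame relation.

**Lemma 4.1.** *Let $A=\mathsf{fp}(c,g)$. For every relation $r$ and all memories $h_0,h_1$ with $h_0\,[\mathsf{eq}(g|_A)*r]\,h_1$, program $c$ takes the same path on $h_0$ and on $h_1$.*

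*Proof.* Both memories agree with $g$ on $A$. By induction along the path taken on $g$, both runs read the same word at every node of that path, so they follow it. ∎

**Corollary 4.2 (Abstraction).** *Suppose that memories $g$ and $h$ agree outside $F\subseteq\mathit{Loc}$. Then $\mathsf{fp}(c,g)$ avoids $F$ if and only if $\mathsf{fp}(c,h)$ does. In that case the two footprints and the two answers are equal.*

*Proof.* If $A=\mathsf{fp}(c,g)$ avoids $F$, then $g\,[\mathsf{eq}(g|_A)*r]\,h$ for the full relation $r$, and the lemma applies. The converse is symmetric. ∎

We will apply the corollary to one memory $g$ and many memories $h$. For each $h$, we need to remember only which insertions produced it and where it may differ from $g$.

Accordingly, for $n^{1/4}\le\ell\le n$, a *frame* of length $\ell$ is a pair $(x,F)$, where $x\in[n]^\ell$ and $F$ is a set of at most $n$ locations. A *world* is a probability distribution $\mu$ on frames of one length. For $A\subseteq\mathit{Loc}$ and $v\in[n]$, put
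$$
A^\bot=\{(x,F)\mid F\cap A=\emptyset\},
\qquad
f_x(v)=\frac n\ell\,\bigl|\{s\mid x_s=v\}\bigr| .
$$
The scaling gives $f_x(v)$ mean $1$ when $x$ is uniform. The *observation closure* of $A$ in $\mu$, at threshold $\theta$, is
$$
A^{\bot\bot}_{\mu,\theta}
=\bigl\{v\in[n]\ \bigm|\ \mathbb E_\mu\bigl[\mathbf 1_{A^\bot}\cdot(f_x(v)-\theta)\bigr]<0\bigr\}.
$$
When $\mu(A^\bot)>0$, it consists of the elements with $\mathbb E_\mu[f_x(v)\mid A^\bot]<\theta$. These are the elements that are inserted unusually rarely by the histories that leave $A$ alone. The threshold lets us handle data structures that sometimes err.

**Example 4.3.** Take the first implementation in Figure 1. Let $x$ be uniform, and let $F$ consist of the cells $\mathtt{mark}[x_s]$. An accepting run of query $q$ has footprint $A=\{\mathtt{mark}[v]\mid v\in S_q\}$. The event $A^\bot$ says that $x$ avoids $S_q$. For $0<\theta\le1$, the closure of $A$ is exactly the set of entries of $S_q$. ∎

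## 5. Properties of the Observation Closure

We need two facts about closures. The first says that any large collection of histories carries a world with small closures. The second says that every world can be approximated by one with a short description.

Call $A$ *relevant* for $\mu$ if $A$ is short and $\mu(A^\bot)\ge\alpha$. Call $\mu$ *spread* if there is a set $B\subseteq[n]$ with $|B|\le n/\sqrt\beta$ such that
$$
\bigl|A^{\bot\bot}_{\mu,\,0.85}\setminus B\bigr|\le n^{4/5}
\qquad\text{for every relevant } A .
$$

**Proposition 5.1.** *Let $\mathcal X\subseteq[n]^\ell$ satisfy $|\mathcal X|\ge n^\ell\exp(-\ell/(200\sqrt\beta))$, and let a frame $(x,F_x)$ be given for each $x\in\mathcal X$. Then some spread world is supported on these frames.*

The set $B$ cannot be dispensed with, since all members of $\mathcal X$ may avoid a common set of elements. What matters is that $B$ does not depend on $A$.

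*Proof of Proposition 5.1.* For $E\subseteq[n]$, let $\#_E(x)$ be the number of entries of $x$ in $E$, and define
$$
\Psi_E(x)=\exp\bigl(0.09\,\ell\,|E|/n-0.1\,\#_E(x)\bigr).
$$
Choose $B$ to maximize $\sum_{x\in\mathcal X}\Psi_B(x)$. Let $\mu$ give $(x,F_x)$ probability proportional to $\Psi_B(x)$.

We first bound $b=|B|/n$. Comparing $B$ with $\emptyset$, and using $1-\exp(-0.1)\ge0.095$, we get
$$
|\mathcal X|\le\sum_{x\in[n]^\ell}\Psi_B(x)
\le n^\ell\exp(0.09\,\ell b)\,(1-0.095\,b)^\ell
\le n^\ell\exp(-\ell b/200).
$$
Hence $b\le1/\sqrt\beta$.

Now let $A$ be relevant, and put $E=A^{\bot\bot}_{\mu,\,0.85}\setminus B$. Since $\Psi_{B\cup E}=\Psi_B\Psi_E$, the choice of $B$ gives $\mathbb E_\mu\Psi_E\le1$. So $\mathbb E_\mu[\Psi_E\mid A^\bot]\le1/\alpha$, and Jensen's inequality yields
$$
0.09\,\ell|E|/n-0.1\,\mathbb E_\mu[\#_E(x)\mid A^\bot]\le\ln(1/\alpha).
$$
By the definition of the closure, $\mathbb E_\mu[\#_E(x)\mid A^\bot]\le0.85\,\ell|E|/n$. Therefore, by (3) and $\ell\ge n^{1/4}$,
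$$
|E|\le200\,(n/\ell)\ln(1/\alpha)\le25\,n^{3/4}\ln n\le n^{4/5}. \qquad ∎
$$

Next, call a world *small* if it is the uniform distribution on a list of $n^3$ frames, with repetitions allowed.

**Proposition 5.2.** *For every world $\mu$ there is a small world $\nu$ such that, for all $A$ relevant for $\mu$,*
$$
A^{\bot\bot}_{\mu,\,0.75}\ \subseteq\ A^{\bot\bot}_{\nu,\,0.8}\ \subseteq\ A^{\bot\bot}_{\mu,\,0.85}.
$$

A small world records neither the contents of the memory nor the query programs. Its description therefore stays short, however much information about $S$ the data structure holds.

*Proof of Proposition 5.2.* Draw the $n^3$ frames independently from $\mu$. For short $A$ and $v\in[n]$, the variable
$$
D_{A,v}=\mathbf 1_{A^\bot}\cdot(f_x(v)-0.8)
$$
takes values in $[-1,n]$. By Hoeffding's inequality and (3),
$$
\Pr\bigl[\,|\mathbb E_\nu D_{A,v}-\mathbb E_\mu D_{A,v}|>\alpha/20\,\bigr]\le2\exp(-n^{3/4}/800).
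$$
By (2) and (4), there are at most $n^{1+L/500}=\exp(O(n^{1/4}\log n))$ pairs $(A,v)$. So some $\nu$ has error at most $\alpha/20$ for all of them.

Let $A$ be relevant. If $v\in A^{\bot\bot}_{\mu,\,0.75}$, then $\mathbb E_\mu D_{A,v}<-\mu(A^\bot)/20\le-\alpha/20$, and hence $\mathbb E_\nu D_{A,v}<0$. If $v\notin A^{\bot\bot}_{\mu,\,0.85}$, then $\mathbb E_\mu D_{A,v}\ge\alpha/20$, and hence $\mathbb E_\nu D_{A,v}\ge0$. These are the two inclusions. ∎

## 6. A General Construction of Hard Families

The family constructed here depends only on $n,L,u,w$, and works against all data structures. Say that a world $\mu$ *exposes* a query $q$ if, for some $A$ relevant for $\mu$, at least $L/10$ entries of $S_q$ lie in $A^{\bot\bot}_{\mu,\,0.75}$.

**Proposition 6.1.** *There is a family $S$ for which every spread world exposes fewer than $\alpha m$ queries.*

The order of the quantifiers is essential. The world may be chosen after seeing $S$, and the set $A$ after seeing $q$.

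*Proof of Proposition 6.1.* A *test* is a pair $(\nu,B)$ of a small world and a set $B\subseteq[n]$ with $|B|\le n/\sqrt\beta$. Query $q$ *fails* the test if one of the following holds:

1. at least $L/20$ entries of $S_q$ lie in $B$;
2. for some short $A$, the set $A^{\bot\bot}_{\nu,\,0.8}\setminus B$ has at most $n^{4/5}$ elements and contains at least $L/20$ entries of $S_q$.

Suppose that $\mu$ is spread with witness $B$, and take $\nu$ from Proposition 5.2. By the two inclusions there, every query exposed by $\mu$ fails $(\nu,B)$. So it is enough to find $S$ such that each test is failed by fewer than $\alpha m$ queries.

Choose all entries of $S$ independently and uniformly, and fix a test. The probability that at least $L/20$ entries of $S_q$ lie in a given set of size at most $\delta n$, where $\delta\le1$, is at most $2^L\delta^{L/20}$. By (4) and $\beta\le n^{1/10}$, each query fails with probability
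$$
p\le 2^L\beta^{-L/40}+n^{L/500}\,2^L\,n^{-L/100}\le\bigl(4\beta^{-1/40}\bigr)^L .
$$
By (3) and $\beta\ge\log^4n$,
$$
p/\alpha\le\bigl(160\,\beta^{-0.024}\bigr)^L\le1/6 .
$$
Different queries fail independently. By (1), the probability that at least $\alpha m$ of them fail is at most $2^{-\alpha m}$, where $\alpha m\ge n^{47/8}$.

There are at most $n^n(2^w+1)^n\le2^{n^2}$ frames of each length. Hence there are at most $n\cdot2^{n^5}\cdot2^n$ tests, and a union bound gives the required family. ∎

## 7. Lower Bound Theorem

Fix the family $S$ of Proposition 6.1, and put $R=\lfloor\sqrt n\rfloor$. We prove the lower bound in a distributional form, which will also cover amortization.

An *experiment* has a random seed $\omega$, uniform elements $v_1,\dots,v_R\in[n]$, and a uniform query $q\in[m]$, all independent. It has memories $h_0,\dots,h_R$, where $h_s$ is a function of $(\omega,v_1,\dots,v_s)$, and a program $c_q$ that is a function of $(\omega,q)$. The experiment is *admissible* if:

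- **(E1)** for each $s$, the expected number of cells in which $h_{s-1}$ and $h_s$ differ is at most $u$;
- **(E2)** $\Pr[c_q\text{ accepts }h_R]\ge0.66$;
- **(E3)** $\Pr[c_q\text{ accepts }h_R\mid v_s=S_q(j)]\le0.34$ for all $s\in[R]$ and $j\in[L]$.

**Theorem 7.1 (Lower Bound Theorem).** *In every admissible experiment, $\mathbb E\,|\mathsf{fp}(c_q,h_R)|>T/100$.*

The proof defines a score that rewards accepting runs and penalizes those in which $S_q$ was hit. Correctness makes the expected score positive. We then pass to a spread world in which all histories share one memory outside their frames. There, Proposition 6.1 shows that the score is too small.

*Proof of Theorem 7.1.* Write $A=\mathsf{fp}(c_q,h_R)$, and suppose that $\mathbb E|A|\le T/100$.

First, we choose an epoch. For $0\le i\le k$, let $\ell_i=\lceil n^{1/4}\rceil\beta^i$, so that $\ell_i\le2n^{0.35}\le R$. Let $\Delta_i$ be the set of cells changed in at least one of the last $\ell_i$ steps. These sets increase with $i$, so there is a fixed $i\in[k]$ such that $C=\Delta_i\setminus\Delta_{i-1}$ satisfies $\mathbb E|A\cap C|\le T/(100k)$.

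Put $\ell=\ell_i$, and let $x\in[n]^\ell$ list the last $\ell$ of the elements $v_s$. Let $G$ be the event that $c_q$ accepts $h_R$ and
$$
|A|\le T,\qquad|A\cap C|\le\tau,\qquad|\Delta_i|\le100u\ell,\qquad|\Delta_{i-1}|\le100u\ell/\beta .
$$
By Markov's inequality and (E1), each of these four conditions fails with probability at most $0.01$. So $\Pr[G]\ge0.62$ by (E2). Define
$$
\rho(x,q)=\frac1L\sum_{j=1}^L f_x(S_q(j))
=\frac n{\ell L}\,\bigl|\{(s,j)\mid x_s=S_q(j)\}\bigr| .
$$
Each event $x_s=S_q(j)$ has probability $1/n$, and $G$ implies acceptance. Thus (E3) gives $\mathbb E[\mathbf 1_G\,\rho]\le0.34$, and
$$
\mathbb E\bigl[\mathbf 1_G\cdot(1-\tfrac32\rho)\bigr]\ge0.62-0.51=0.11. \tag{5}
$$

Second, we sample cells. Form $Z\subseteq C$ by including each cell independently with probability $1/\beta$, and let $F=C\setminus Z$. Define
$$
Y_0=\mathbf 1_G\cdot\mathbf 1[A\cap F=\emptyset]\cdot\beta^{|A\cap Z|-\tau}\cdot(1-\tfrac32\rho).
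$$
Given everything except $Z$, the event $A\cap F=\emptyset$ has probability $\beta^{-|A\cap C|}$, and on this event $A\cap Z=A\cap C$. It follows that $Y_0\le1$ and, by (5), that $\mathbb EY_0\ge0.11\beta^{-\tau}$.

The score is $Y=Y_0\cdot\mathbf 1[\,|Z|\le200u\ell/\beta\,]$. It can differ from $Y_0$ only when $|C|\le100u\ell$ and $|Z|>200u\ell/\beta$. By (1) and $\ell/\beta\ge n^{1/4}$, that event has probability at most $\exp(-n^{1/4})$. Hence
$$
\mathbb EY\ge0.1\,\beta^{-\tau}=4\alpha .
$$

Third, we find a common memory. Fix $\omega$ and $v_1,\dots,v_{R-\ell}$ so that the conditional expectation of $Y$ is at least $4\alpha$. This fixes $h_{R-\ell}$ and all the programs $c_q$. Let $y(x,Z)$ be the average of $Y$ over $q$. Since $y\le1$, we have $y\ge3\alpha$ with probability at least $\alpha$. So, for at least $\alpha n^\ell$ values of $x$, we can choose a sample $Z_x$ with
$$
y(x,Z_x)\ge3\alpha. \tag{6}
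$$
For these pairs the size conditions on $\Delta_i$, $\Delta_{i-1}$ and $Z_x$ hold, because they do not involve $q$ and $y$ is nonzero.

The *record* of such an $x$ consists of $Z_x$ and the restriction of $h_R$ to $\Delta_{i-1}\cup Z_x$. It is specified by at most $300u\ell/\beta$ triples, each consisting of a location, a word and a flag for membership in $Z_x$. The number of possible records is therefore at most
$$
(2^{2w+1}+1)^{300u\ell/\beta}\le\exp(900\,uw\ell/\beta)=\exp(900\,\ell\beta^{-3/4}).
$$
Let $\mathcal X$ be a largest set of such $x$ with a common record. Since $\beta\ge\log^4n$ and $\ell/\sqrt\beta\ge n^{1/4}$, (3) gives
$$
|\mathcal X|\ge\alpha\,n^\ell\exp(-900\,\ell\beta^{-3/4})\ge n^\ell\exp\bigl(-\ell/(200\sqrt\beta)\bigr).
$$
Write $Z$ for the common sample, and let $g$ be $h_{R-\ell}$ overwritten with the recorded words. For $x\in\mathcal X$, let $F_x$ be the corresponding set $C\setminus Z$. Then $|F_x|\le100u\ell\le n$, and the final memory for $x$ agrees with $g$ outside $F_x$. Proposition 5.1 gives a spread world $\mu$ supported on the frames $(x,F_x)$.

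Fourth, we apply abstraction. Let $A_q=\mathsf{fp}(c_q,g)$, and define
$$
\gamma_q=
\begin{cases}
\beta^{|A_q\cap Z|-\tau}&\text{if } c_q \text{ accepts } g,\ |A_q|\le T \text{ and } |A_q\cap Z|\le\tau,\\
0&\text{otherwise.}
\end{cases}
$$
Neither $A_q$ nor $\gamma_q\in[0,1]$ depends on $x$. By Corollary 4.2, for $x\in\mathcal X$ the score of $(x,Z,q)$ equals
$$
\gamma_q\cdot\mathbf 1[A_q\cap F_x=\emptyset]\cdot\bigl(1-\tfrac32\rho(x,q)\bigr).
$$
Inequality (6) holds for every $x\in\mathcal X$, so we may average it under $\mu$:
$$
3\alpha\le\frac1m\sum_{q=1}^m\gamma_q\,\mathbb E_\mu\Bigl[\mathbf 1_{A_q^\bot}\cdot\bigl(1-\tfrac32\rho(x,q)\bigr)\Bigr]. \tag{7}
$$

Finally, we bound the right-hand side. We may ignore queries with $\gamma_q=0$, so assume that $A_q$ is short. There are three cases.

- If $\mu(A_q^\bot)<\alpha$, the summand is less than $\alpha$. Such queries contribute at most $\alpha$ to (7).
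- If $\mu$ exposes $q$, the summand is at most $1$. By Proposition 6.1, such queries contribute at most $\alpha$.
- Otherwise $A_q$ is relevant and $q$ is not exposed. Then more than $9L/10$ entries $v$ of $S_q$ satisfy $\mathbb E_\mu[f_x(v)\mid A_q^\bot]\ge0.75$. So $\mathbb E_\mu[\rho(x,q)\mid A_q^\bot]\ge0.675>2/3$, and the summand is negative.

The right-hand side of (7) is thus at most $2\alpha$, a contradiction. ∎

*Proof of Theorem 3.1.* Given a data structure for $S$, let $\omega$ consist of its random choices. Let $h_s$ be its memory after inserting $v_1,\dots,v_s$, and let $c_q$ be the program for $\mathsf{disjoint}(q)$.

The bound on the insertion time gives (E1). The list $S_q$ meets the inserted set with probability at most $RL/n\le n^{-1/4}$. So the query accepts with probability at least $\frac23(1-n^{-1/4})$, which gives (E2). If $v_s=S_q(j)$, then acceptance is an error. Since $\omega$ is independent of the operations, this gives (E3).

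By Theorem 7.1, the query time exceeds $T/100$. The stated bound follows because $k\ge\log n/(80\log(uw))$. ∎

## 8. Examples

In this section graphs have $N$ vertices and start with no edges, and $\log N\le w=O(\log N)$. We consider four problems:

- **(a)** reachability between given vertices of a directed acyclic graph, under edge insertions;
- **(b)** estimating the distance $d$ between given distinct vertices of an undirected graph by a value in $[d,2d)$, or by $\infty$ if they are disconnected, under edge insertions;
- **(c)** reachability between two fixed vertices of a directed graph, under edge insertions and deletions;
- **(d)** acyclicity of a directed graph, under edge insertions and deletions.

One construction serves for all four. Put $n=\lfloor N^{1/8}\rfloor$ and $L=\lceil\log^2n\rceil$, so that $T=\Theta(k^2)$. Take a vertex for each $q\in[m]$, a vertex for each $v\in[n]$, and $n^7$ *sink* vertices. Begin by inserting the edges $q\to v$ for all $v\in S_q$.

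Any sink $z$ can now represent a set $X$. To insert $v$, add the edge $v\to z$. Insertions of edges already present are skipped. The query $\mathsf{disjoint}(q)$ is simulated as follows.

In (a), $S_q$ meets $X$ exactly when $q$ reaches $z$. In (b), we forget the directions. The graph is then bipartite, with $q$ and $z$ on the same side. Their distance is $2$ if $S_q$ meets $X$ and at least $4$ otherwise, so the estimate decides the query.

In (c), take the fixed vertices $a,b$ to be two further vertices. We insert $a\to q$ and $z\to b$, ask whether $a$ reaches $b$, and delete both edges. In (d), we insert $z\to q$, test acyclicity, and delete the edge. Each simulation uses at most five operations, exactly one of which is a query.

**Corollary 8.1.** *Every data structure for (a) or (b) with insertion time at most $u$, where $u\ge1$ is an integer and $uw\le N^{1/400}$, has query time $\Omega((\log N/\log(uw))^2)$.*

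*Proof.* Condition (2) holds. Use one sink, and let $h_0$ be the memory after the initial edges have been inserted. The experiment in the proof of Theorem 3.1 is then admissible, so Theorem 7.1 applies. ∎

The remaining sinks let us repeat the experiment until the cost of the initial edges is negligible.

**Corollary 8.2.** *For every data structure for any of (a)–(d), there is a sequence of polynomially many operations whose expected cost per operation is $\Omega((\log N/\log\log N)^2)$.*

*Proof.* Take $u=\lceil13\log^2n\rceil$ and the corresponding family $S$. After the initial edges, run one *episode* for each sink. An episode has $2R$ *rounds*. Each round simulates a uniformly random query and then a uniformly random insertion. The sequence has at most $M=13Rn^7$ operations. Write its expected total cost as $tM$. We may assume that $t\le\log^2n$, since otherwise the claim holds.

Choose an episode and an offset $o\in\{0,\dots,R-1\}$ uniformly. Let $v_1,\dots,v_R$ be the insertions of rounds $o+1,\dots,o+R$ of that episode, and let $q$ be the query of the next round. Let $h_s$ be the memory after $o+s$ rounds of the episode, and let $c_q$ be the program that simulates $q$. Put all other random choices into $\omega$, including the episode, the offset and the coins of the data structure.

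For each fixed $s\in[R+1]$, round $o+s$ of the chosen episode is uniformly distributed over $Rn^7$ distinct rounds. Its expected cost is therefore at most $tM/(Rn^7)=13t\le u$. This gives (E1), and also $\mathbb E|\mathsf{fp}(c_q,h_R)|\le13t$.

At most $2R$ elements have been inserted at the current sink. So (E2) and (E3) follow as in the proof of Theorem 3.1. By Theorem 7.1,
$$
13t>T/100=\Omega\bigl((\log N/\log\log N)^2\bigr).
$$
Some fixed sequence has expected cost at least $tM$, and its length is at most $M$. ∎

Our last example replaces disjointness by the question of whether $|S_q\cap X|$ is even, with $S_q$ regarded as a set. Condition (E2) holds as before. Given $v_s=S_q(j)$, the intersection has exactly one element with probability at least $1-RL/n$, so (E3) holds too. Theorem 3.1 and Corollary 3.2 therefore also hold for inner product over $\mathbb F_2$ under insertions. For long lists this gives the same bound as Ko [8], and for short lists it shows that scanning is again optimal.

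## 9. Conclusion and Future Work

We have shown that dynamic set disjointness and reachability are subject to the $\Omega((\log n/\log\log n)^2)$ bound previously known for weighted and parity problems. For lists up to that length, the query time of disjointness is determined within a constant factor. The relational reading of a query is what makes this possible: one run constrains every history whose private cells it avoids.

These results do not prove Pătraşcu's Multiphase Conjecture, which predicts a polynomial bound. They also use the fact that $X$ arrives through individual insertions, as it does in graph problems, and they do not apply when $X$ is supplied in one batch. Ko [8] explains why passing $\log^2n$ appears to require new methods.

The construction in Section 6 needs the set examined by a query to have a longer description than the query's footprint. This fails for two-dimensional range parity, where a range is named by $O(\log n)$ bits. It would be interesting to know whether closures can be described economically enough to handle that problem.

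## References

[1] A. Abboud and V. Vassilevska Williams. Popular conjectures imply strong lower bounds for dynamic problems. *FOCS*, 2014.

[2] I. Althöfer. On sparse approximations to randomized strategies and convex combinations. *Linear Algebra and its Applications* 199, 1994.

[3] L. Babai, P. Frankl and J. Simon. Complexity classes in communication complexity theory. *FOCS*, 1986.

[4] L. Birkedal and H. Yang. Relational parametricity and separation logic. *Logical Methods in Computer Science* 4(2:6), 2008.

[5] J. Brody and K. G. Larsen. Adapt or die: polynomial lower bounds for non-adaptive dynamic data structures. *Theory of Computing* 11, 2015.

[6] M. Fredman and M. Saks. The cell probe complexity of dynamic data structures. *STOC*, 1989.

[7] M. Göös, S. Lovett, R. Meka, T. Watson and D. Zuckerman. Rectangles are nonnegative juntas. *SIAM Journal on Computing* 45(5), 2016.

[8] Y. K. Ko. An $\Omega((\log n/\log\log n)^2)$ cell-probe lower bound for dynamic Boolean data structures. *FOCS*, 2026. Full version: arXiv:2603.25914.

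[9] Y. K. Ko and O. Weinstein. An adaptive step toward the multiphase conjecture. *FOCS*, 2020.

[10] K. G. Larsen. The cell probe complexity of dynamic range counting. *STOC*, 2012.

[11] K. G. Larsen, O. Weinstein and H. Yu. Crossing the logarithmic barrier for dynamic Boolean data structure lower bounds. *STOC*, 2018.

[12] K. G. Larsen and H. Yu. Super-logarithmic lower bounds for dynamic graph problems. *FOCS*, 2023.

[13] R. Panigrahy, K. Talwar and U. Wieder. Lower bounds on near neighbor search via metric expansion. *FOCS*, 2010.

[14] M. Pătraşcu. Towards polynomial lower bounds for dynamic problems. *STOC*, 2010.

[15] M. Pătraşcu and E. D. Demaine. Logarithmic lower bounds in the cell-probe model. *SIAM Journal on Computing* 35(4), 2006.

[16] A. A. Razborov. On the distributional complexity of disjointness. *Theoretical Computer Science* 106(2), 1992.

[17] A. Siegel. On universal classes of extremely random constant-time hash functions. *SIAM Journal on Computing* 33(3), 2004.

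[18] A. C. Yao. Should tables be sorted? *Journal of the ACM* 28(3), 1981.
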